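# The differential field of logarithmic transseries is distal and model complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gehret and Kaplan proved that the asymptotic couple of the field $\mathbb T_{\log}$ of logarithmic transseries is distal. We prove that the ordered valued differential field $\mathbb T_{\log}$ itself is distal. We also prove that its theory is model complete and decidable, and we determine the structure it induces on its value group and constant field.

## 1. Introduction

Put $\ell_0=x$, $\ell_{n+1}=\log\ell_n$, and
$$\mathbb T_{\log}=\bigcup_n\mathbb R[[\ell_0^{\mathbb R}\cdots\ell_n^{\mathbb R}]].$$
We use the language $\{0,1,+,-,\cdot,\partial,\le,\preceq\}$. The logarithmic derivative induces a map $\psi$ on the value group $\Gamma_{\log}$. The pair $(\Gamma_{\log},\psi)$ is the *asymptotic couple* of $\mathbb T_{\log}$.

**Previous results.** Gehret proved quantifier elimination and NIP for this couple [G1, G2]. Gehret and Kaplan proved that it is distal [GK]. Gehret, Kaplan and Pynn-Coates proved that it is d-minimal and classified its dimension functions [GKP]. The field $\mathbb T$ of logarithmic-exponential transseries is model complete [ADH] and distal [ACGZ]. Those results use closure under exponential integration, which fails in $\mathbb T_{\log}$.

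A good model theory for the field $\mathbb T_{\log}$ is conjectured in Gehret's thesis [G3]. It is still listed as conjectural in [GKP], as is the statement that the structure induced on $\mathbb R$ is semialgebraic. To my knowledge, even NIP was open for the field.

**Theorem 1.**

1. The ordered valued differential field $\mathbb T_{\log}$ is distal. In particular, it is NIP.
2. Its theory is model complete and decidable. It is axiomatized by the theory $T$ of Section 4.
3. The structure it induces on $\Gamma_{\log}$ and $\mathbb R$, with arbitrary parameters, is exactly the two-sorted couple $(\Gamma_{\log},\mathbb R,\psi)$ with scalar multiplication by the ordered field $\mathbb R$. This two-sorted structure is distal. Every subset of $\mathbb R^n$ definable in $\mathbb T_{\log}$ is semialgebraic.

The couple in [GK] is a reduct of the structure in (3). Distality does not pass to reducts, so the theorem of [GK] is not a formal corollary, and we do not use it. Its corollaries do extend to the whole field: by [CSt], every definable relation in $\mathbb T_{\log}$ has the strong Erdős–Hajnal property, and no infinite field of positive characteristic is interpretable.

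**Method.** The difficulty is to control new logarithmic derivatives in an extension. We adjoin an element $\gamma$ behaving like $1/(\ell_0\ell_1\ell_2\cdots)$ and use the derivation $\gamma^{-1}\partial$. The relevant pseudocauchy sequences then converge so slowly that polynomials in their limits are governed by their linear parts. One linear approximation axiom therefore suffices.

That axiom is in the spirit of the optimal approximation property of [DK] and of Gehret's $\Psi$-closedness [G3]. The NIP argument adapts one of Jahnke and Simon [JS]. Distality then follows using the theory of compressible types [BKS].

## 2. Background on H-fields

We follow [ADH]. An H-field $K$ has constant field $C$, valuation $v:K^\times\to\Gamma$, and valuation ring $\mathcal O=C+\mathfrak o$, where $\mathfrak o$ is the maximal ideal. Subscripts indicate the field when necessary. We write $f\preceq g$, $f\prec g$ and $f\sim g$ for $vf\ge vg$, $vf>vg$ and $f-g\prec g$. The value of a tuple is the minimum of the values of its entries. Put
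$$f^\dagger=f'/f,\qquad K^\dagger=\{f^\dagger:f\in K^\times\},\qquad \psi(vf)=v(f^\dagger)\quad(vf\neq0),$$
$$\Psi=\psi(\Gamma\setminus\{0\}),\qquad I(K)=\{f\in K:vf>\Psi\}.$$
The map $\epsilon\mapsto\epsilon+\psi(\epsilon)$ is injective, and $\epsilon+\psi(\epsilon)>\Psi$ for $\epsilon>0$. Thus $\partial\mathcal O\subseteq I(K)$. A differential subfield of an H-field is an H-field if its constants map onto its residue field. Embeddings preserve order, valuation and derivation.

We use ω-freeness and newtonianity only through the following published facts.

**(F1)** $\mathbb T_{\log}$ is a real closed ω-free newtonian H-field, and the class of such fields is recursively axiomatizable [ADH, §11.7, Chapter 14, Theorem 15.0.1].

**(F2)** Let $K$ be an ω-free H-field. Every element of $\Gamma$ has the form $\epsilon+\psi(\epsilon)$. For each $a\in K$ there is $f$ with $vf\in\Psi$ and $a-f^\dagger\succeq f$. If $K$ is also newtonian, then $K$ is henselian, $\partial K=K$, and $I(K)=(1+\mathfrak o)^\dagger$ [ADH, 11.6.1, 11.6.8, 11.7.3, §14.2].

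**(F3)** The union of an increasing sequence of H-fields whose $\Psi$-sets have strictly increasing maxima is ω-free. Moreover, ω-freeness passes to the real closure and to H-subfields with the same value group [ADH, 11.7.15, 11.7.20, 11.7.23].

**(F4)** An ω-free H-field $E$ has a *newtonization*. This is an immediate ω-free newtonian H-field extension that embeds over $E$ into every ω-free newtonian H-field extension of $E$ [ADH, 13.6.1, 14.5.4], [P, Theorem B].

**(F5)** Let $E$ be an ω-free newtonian H-field. Let $y,\bar y$ lie in H-field extensions, and suppose that $v(y-E)$ has no maximum and $v(\bar y-a)=v(y-a)$ for all $a\in E$. Then $E\langle y\rangle$ is immediate over $E$, and $y\mapsto\bar y$ gives an isomorphism $E\langle y\rangle\cong E\langle\bar y\rangle$ over $E$. This combines [ADH, 11.4.7, 11.4.8] with [ADH, 14.0.2], [P, Theorem A].

If $v(y-E)$ has no maximum, the condition on $\bar y$ holds whenever $\bar y$ realizes the same order cut in $E$ as $y$. Indeed, given $a$, choose $a_1\in E$ with $y-a_1\prec y-a$. Both $y$ and $\bar y$ are then within $|a_1-a|/2$ of $a_1$. We call this the *cut remark*. It applies equally to convexly valued ordered vector spaces.

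**Lemma 2.** Let $E\subseteq F$ be an immediate extension of H-fields, with $F$ ω-free. Every embedding of $E$ into an ω-free newtonian H-field $M$ extends to an embedding of $F$ into an elementary extension of $M$.

*Proof.* We may assume that $F$ is newtonian, that $M$ is $|F|^+$-saturated, and that the embedding has no proper extension inside $F$. By (F3) and (F4), $E$ is then ω-free and newtonian. If $y\in F\setminus E$, we can realize its cut in $M$ and extend the embedding by (F5). Hence $E=F$. ∎

## 3. Logarithmic couples and logarithmic fields

A *logarithmic couple* is a two-sorted structure $(\Gamma,C,\psi)$, where $\Gamma$ is an ordered vector space over a real closed field $C$ and $\psi:\Gamma\setminus\{0\}\to\Gamma^{>0}$ satisfies the axioms below. We write $\Psi$ for the image of $\psi$, put $\Psi^0=\Psi\cup\{0\}$, and set $\psi(0)=\infty$.

- **(C1)** $\psi(c\epsilon)=\psi(\epsilon)$ for $c\in C^\times$, and $0<\epsilon\le\eta$ implies $\psi(\epsilon)\ge\psi(\eta)$. If $\psi(\epsilon)=\psi(\eta)\ne\infty$, then $\psi(\epsilon-c\eta)>\psi(\epsilon)$ for some $c\in C$.
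- **(C2)** $(\Psi^0,<)\equiv(\mathbb N,<)$. We write $s$ for its successor function.
- **(C3)** $\psi(\beta-\alpha)=s\alpha$ for $\alpha<\beta$ in $\Psi^0$.
- **(C4)** For each $\epsilon\in\Gamma$ there is $\alpha\in\Psi$ with $\psi(\epsilon-\alpha)\le\alpha$.

By (C1), $\psi$ is a valuation, and every finite-dimensional subspace has a basis with distinct $\psi$-values. By (C3), extensions of logarithmic couples preserve $s$, so they are elementary on $\Psi^0$.

Suppose that $\beta>\Psi$ lies in the $\Psi$-set of an extension. With $\alpha$ as in (C4), axiom (C3) gives:
$$\epsilon-\beta\text{ has the same sign and }\psi\text{-value as }\epsilon-\alpha.\tag{1}$$

The next lemma is a two-sorted counterpart of the embedding lemmas in [G1].

**Lemma 3.** Let $(\Gamma_i,C_i,\psi)$, $i=1,2$, be logarithmic couples extending a logarithmic couple $(\Gamma,C,\psi)$, the second being $|\Gamma_1|^+$-saturated. Any elementary embeddings $C_1\to C_2$ over $C$ and $\Psi_1^0\to\Psi^0_2$ over $\Psi^0$ extend to an embedding of couples over $\Gamma$. Consequently, the theory of logarithmic couples is model complete.

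*Proof.* Bases with distinct values show that $C_1\Gamma\cong C_1\otimes_C\Gamma$, with uniquely determined order and valuation. They also show that $\psi(\sum c_j\epsilon_j)=\min\psi(\epsilon_j)$ for $\epsilon_j\in\Gamma$ and $C$-independent $c_j\in C_1$. Thus $C_1\Gamma$ embeds. Taking one $c_j$ equal to $1$ shows that (C4), and hence (1), holds for $\epsilon\in C_1\Gamma$.

Next consider $\xi=\epsilon+\sum c_i\alpha_i$, with $\epsilon\in C_1\Gamma$, $c_i\in C_1$ and distinct $\alpha_i\in\Psi_1\setminus\Psi$. If some $\alpha_i>\Psi$, let $\beta=\max\alpha_i$. Otherwise choose $\beta\in\Psi$ above all $\alpha_i$. Then
$$\xi=\Big(\epsilon+\big(\textstyle\sum c_i\big)\beta\Big)+\sum c_i(\alpha_i-\beta).$$
The first summand is zero or has value in $\Psi$. By (1), its sign and value can be computed in $C_1\Gamma$. The other nonzero summands have distinct values $s\alpha_i\notin\Psi$. So the given data determine the sign and value of $\xi$, and $C_1\Gamma+C_1\Psi_1$ embeds.

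If a subspace $G\subseteq\Gamma_1$ contains $\Psi_1$, then $\psi(G\setminus\{0\})=\Psi_1$. By (C1), an element outside $G$ has no best approximation in $G$. We can adjoin it by saturation and the cut remark. Zorn's lemma completes the embedding, and Robinson's test gives model completeness. ∎

A *logarithmic field* is a real closed ω-free newtonian H-field $K$ such that $K^\dagger$ is a $C$-subspace of $K$, $\Psi>0$, and (C2) and (C3) hold. The field $\mathbb T_{\log}$ is an example, since $\mathbb T_{\log}^\dagger=\sum_n\mathbb R\ell_n^\dagger+I(\mathbb T_{\log})$.

For a logarithmic field define
$$e:K^\dagger\to\Gamma,\qquad e(f^\dagger)=vf.$$
By (F2), this surjection has kernel $I(K)$. Give $\Gamma$ the scalar multiplication that makes $e$ linear over $C$. For $y\in K^\dagger\setminus I(K)$ we have
$$vy=\psi(e(y)),\qquad y>0\iff e(y)<0.\tag{2}$$
This gives (C1), and (F2) gives (C4). So $(\Gamma,C,\psi)$ is a logarithmic couple. It is interpretable in $K$, and extensions of logarithmic fields induce extensions of couples.

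If $f>0$ and $vf=\alpha\in\Psi^0$, then (F2) provides a *log sequence over $f$*, that is, elements $x_n$ with $x_0'=f$ and $x_{n+1}'=x_n^\dagger$. By (C3) and the injectivity of $\epsilon\mapsto\epsilon+\psi(\epsilon)$,
$$x_n>0,\qquad vx_n=s^n\alpha-s^{n+1}\alpha,\qquad \psi(vx_n)=s^{n+1}\alpha.\tag{3}$$

## 4. The approximation axiom

Let $K$ be a logarithmic field. A *gap element over $K$* is an element $\gamma>0$ of an H-field extension such that $\Psi_K<v\gamma<v(I(K))$ and
$$\gamma^\dagger-f^\dagger\prec f\qquad\text{for all }f\in K\text{ with }vf\in\Psi_K.$$
If $L\supseteq K$ is a logarithmic field, then by (C3) every $\gamma\in L^{>0}$ with $\Psi_K<v\gamma\in\Psi_L$ is a gap element. Such elements exist in elementary extensions of $K$.

**Lemma 4.** The pair $(K\langle\gamma\rangle,\gamma)$ is independent of the gap element $\gamma$, up to isomorphism over $K$. The field $\widetilde K=K\langle\gamma\rangle$ is an H-field with constant field $C_K$, value group $\Gamma_K\oplus\mathbb Zv\gamma$, and $\Psi$-set $\Psi_K$. For differential polynomials $P,Q$ over $K$, we have $P(\gamma)\preceq Q(\gamma)$ if and only if $P(f)\preceq Q(f)$ for all $f\in K^{>0}$ with $vf\in\Psi_K$ sufficiently large.

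*Proof.* Given $a\in K$, take $f$ as in (F2). Then
$$v(\gamma^\dagger-a)=v(f^\dagger-a)<v(\gamma^\dagger-f^\dagger).$$
By (F5), $K\langle\gamma^\dagger\rangle$ is a uniquely determined immediate extension of $K$. The value $v\gamma$ realizes a prescribed cut in the divisible group $\Gamma_K$, and this determines $K\langle\gamma^\dagger\rangle(\gamma)$. The $\Psi$-set is computed by (1). The last assertion follows from uniqueness and compactness. ∎

Put
$$\delta=\gamma^{-1}\partial,\qquad \Theta_K=\Psi_K-v\gamma,\qquad V_K=\gamma^{-1}(K^\dagger+C_K\gamma^\dagger).$$
Every element of $\Theta_K$ is the value of an element of $V_K$.

> **Axiom (A).** Let $m\geq1$, $a\in\widetilde K$, $b_1,\dots,b_m\in\widetilde K^\times$, $j_1,\dots,j_m\in\mathbb N$ and $\theta\in\Theta_K$. Suppose the pairs $(vb_l,j_l)$ are distinct. Then
> $$\min\Big\{v\Big(a+\sum_l b_l\delta^{j_l}y_l\Big),\,vb_1,\dots,vb_m\Big\}$$
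> attains a maximum as $y$ ranges over the tuples in $V_K^m$ with $vy\ge\theta$.

Elements of $\widetilde K$ are quotients of differential polynomials in $\gamma$. Once $m$, the $j_l$, and the orders and degrees of these polynomials are bounded, Lemma 4 expresses (A) by a first-order sentence about $K$. So (A) is a recursive axiom scheme.

**Let $T$ be the theory of logarithmic fields satisfying (A).**

**Proposition 5.** $\mathbb T_{\log}\models T$.

*Proof.* Let $K=\mathbb T_{\log}$. We work in the Hahn field over $\mathbb R$ whose monomials are all formal products $\prod_{n\in\mathbb N}\ell_n^{r_n}$ with real exponents. With termwise differentiation it is an H-field [DHK, Lemma 3.2]. The monomial $\gamma=\prod_n\ell_n^{-1}$ is a gap element over $K$. Put $h_n=\ell_n^\dagger/\gamma=\prod_{k>n}\ell_k$. Then
$$-\gamma^\dagger/\gamma=\sum_nh_n,\qquad \delta h_n=h_n\sum_{k>n}h_k.\tag{4}$$
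The values $vh_n$ enumerate $\Theta_K$ and are cofinal in the negative values. Modulo infinitesimals, which do not affect (A), $V_K$ consists of the series $\sum r_nh_n$ with $(r_n)$ eventually constant.

Fix an instance of (A), with $\theta=vh_{n_0}$. After scaling, we may assume that $a$ and the $b_l$ lie in the differential ring $R_0=K\{\gamma^\dagger\}[\gamma^{\pm1}]$, and that $\min vb_l=0$. For the moment allow arbitrary series $y_l=\sum_{n\ge n_0}r_{ln}h_n$, and put $u(y)=a+\sum b_l\delta^{j_l}y_l$.

For each $n$, the condition $u(y)\preceq h_n$ is a system of affine equations in the finitely many unknowns $r_{lk}$ with $k\le n$. Suppose one of these systems has no solution. Then $v(u(y))$ depends only on those unknowns. It therefore takes finitely many values, and (A) holds.

Otherwise every finite subsystem of the union of these systems is solvable. By linear algebra the union is solvable, so there is $y$ with $u(y)\preceq1$. It remains to make the coefficients of $y$ eventually constant.

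Write $b_l=c_l+\varepsilon_l$ with $c_l\in\mathbb R$ and $\varepsilon_l\prec1$. A sufficiently late tail of $y_l$ contributes only an infinitesimal to $\varepsilon_l\delta^{j_l}y_l$. Hence we may truncate $y_l$ when $c_l=0$. For the same reason, there is $a_1\in R_0$ with
$$a_1+\sum_{c_l\ne0}c_l\delta^{j_l}y_l\preceq1.\tag{5}$$
The $j_l$ in this sum are distinct. By (4), $\delta^jh_n$ is $h_n$ times a homogeneous series of degree $j$ in $h_{n+1},h_{n+2},\dots$, in which $h_{n+1}^j$ has coefficient $1$. Since $h_nh_{n+1}^j\succ1$, relation (5) shows that, for $c_l\neq0$, the coefficient of $h_nh_{n+1}^{j_l}$ in $a_1$ is $-c_lr_{ln}$.

For large $N$, $a_1$ is a finite sum of terms $f\gamma^kq$, where $f\in\mathbb R[[\ell_0^{\mathbb R}\cdots\ell_N^{\mathbb R}]]$, $k\in\mathbb Z$, and $q$ is a product of series $\delta^i(\sum_{n>N}h_n)$. Each such $q$ is *quasisymmetric*: for $N<n_1<\dots<n_t$, the coefficient of $h_{n_1}^{k_1}\cdots h_{n_t}^{k_t}$ depends only on $(k_1,\dots,k_t)$. Indeed, products preserve this property, and so does $\delta$ by (4).

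The groups $\ell_0^{\mathbb R}\cdots\ell_N^{\mathbb R}$, $\gamma^{\mathbb Z}$ and $h_n^{\mathbb Z}$ ($n>N$) generate their direct sum. It follows that the coefficient of $h_nh_{n+1}^j$ in $a_1$ is independent of $n>N$. So $(r_{ln})_n$ is eventually constant whenever $c_l\ne0$. The maximum in (A) is therefore attained and equals $0$. ∎

## 5. From linear forms to polynomials

Let $E\subseteq\Omega$ be valued fields of residue characteristic zero, and let $u\in\Omega^m$. Let $S_1,\dots,S_m\subseteq\Gamma_E^{<0}$ be nonempty. Assume that for each $\theta\in S_i$ there are $\theta'\in S_i$ with $2\theta'\ge\theta$, and $a\in E$ with $v(u_i-a)\ge\theta$.

For $P\in E[U_1,\dots,U_m]$ and $\mathbf k\in\mathbb N^m$, let $P_{\mathbf k}$ be the $\mathbf k$-th partial derivative divided by $\mathbf k!$. Call $P$ *steady* if there is $\theta\in\prod S_i$ such that
$$vP_{\mathbf k}(u)+\mathbf k\cdot\theta>vP(u)\qquad\text{for all }\mathbf k\ne0.\tag{6}$$
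Increasing $\theta$ preserves (6). By Taylor's formula, (6) also holds at every point $a$ of the box $\{a:v(a_i-u_i)\ge\theta_i\text{ for all }i\}$, and there $P(a)\sim P(u)\neq0$.

**Lemma 6.** If all polynomials of degree one are steady, then all nonzero polynomials are steady.

*Proof.* Nonzero constants are steady. Let $\deg P\ge2$. By induction, the nonzero partial derivatives $P_i=\partial P/\partial U_i$ are steady, with a common $\theta$. Choose $\theta'\in\prod S_i$ with $2\theta'_i\ge\theta_i$, and $a\in E^m$ with $v(u_i-a_i)\ge\theta_i'$. Put $w_i=vP_i(a)=vP_i(u)$.

Let $|\mathbf k|\ge2$ and $P_{\mathbf k}\ne0$. Choose $i$ in the support of $\mathbf k$ with $\theta_i'$ largest. Let $\mathbf n$ be $\mathbf k$ with its $i$-th entry lowered by one, and choose $l$ in the support of $\mathbf n$. Steadiness of $P_i$ gives
$$v\big(P_{\mathbf k}(a)(u-a)^{\mathbf k}\big)>w_i+\mathbf n\cdot(\theta'-\theta)+\theta_i'\ge w_i+2\theta_l'-\theta_l\ge w_i.$$

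The polynomial $Q=P(a)+\sum P_i(a)(U_i-a_i)$ has degree one. So there is $\theta''\ge\theta$ in $\prod S_i$ with $vQ(u)<w_i+\theta_i''$ for all $i$. Since $\theta_i''<0$, Taylor's formula and the estimate above give $P(u)\sim Q(u)$.

Finally, for any $\mathbf k\ne0$ and any $i$ in its support,
$$vP_{\mathbf k}(u)+\mathbf k\cdot\theta''\ge w_i+\theta_i''>vP(u).$$
Thus $P$ is steady. ∎

## 6. The embedding theorem

**Theorem 7.** Let $K\models T$, and let $L,M$ be logarithmic fields extending $K$, with $M$ being $|L|^+$-saturated. Every embedding of couples $\sigma:(\Gamma_L,C_L)\to(\Gamma_M,C_M)$ over $(\Gamma_K,C_K)$ is induced by an embedding $L\to M$ over $K$.

The proof occupies this section. Call an embedding of an H-subfield of $L$ into $M$ *compatible* if it agrees with $\sigma$ on values and constants.

### Step 0. Preparation

Write $L_0$ for the original field $L$. By saturation, it suffices to embed $L_0$ compatibly over $K$ into an elementary extension of $M$.

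Replace $(L,M,\sigma)$ by an elementary extension containing a positive $\gamma\in L^\dagger$ with $\Psi_{L_0}<\beta:=v\gamma\in\Psi_L$. Put $\Omega=L_0\langle\gamma\rangle$. Now replace $(L,\Omega,M,\sigma)$ by an $\aleph_1$-saturated elementary extension. By Lemma 4 and elementarity:

- $\Omega$ is an H-subfield of $L$ containing $L_0$ and $\gamma$, with real closed constant field;
- $\Psi_\Omega<\beta$, and for $\alpha\in\Psi_L$ we have $\alpha\in\Psi_\Omega\iff s\alpha\in\Psi_\Omega$;
- $\Omega$ and $M$ are $\aleph_1$-saturated.

In this section $C$, $\mathcal O$ and $\mathfrak o$ refer to $\Omega$. Put
$$\delta=\gamma^{-1}\partial,\qquad\Theta=\Psi_\Omega-\beta,\qquad V=\Omega\cap\gamma^{-1}L^\dagger.$$
For $\theta=\alpha-\beta\in\Theta$, put $\theta^+=s\alpha-\beta$, and write $\theta^{+k}$ for the iterates. By (C3), $\psi(\theta)=s\alpha$. Hence
$$\theta<\theta'\text{ in }\Theta\ \Longrightarrow\ n|\theta'|<|\theta|\text{ for all }n.\tag{7}$$
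By induction on $j$, for $y\in\Omega$,
$$vy=\theta\in\Theta\ \Longrightarrow\ v(\delta^jy)=\theta+j\theta^+,\qquad y\in\mathcal O\ \Longrightarrow\ \delta^jy\in\mathcal O.\tag{8}$$

The negative values of the $C$-space $V$ lie in $\Theta$. Indeed, such a value is $\alpha-\beta\in\Gamma_\Omega$ with $\alpha\in\Psi_L$, and then $s\alpha=\psi(\alpha-\beta)\in\Psi_\Omega$.

If $0\ne y\in\mathfrak o$, then $vy+\beta>vy+\psi(vy)>\Psi_L$. Thus $\gamma\mathfrak o\subseteq I(L)=\ker e$. Since $\gamma\in L^\dagger$, it follows that $\mathcal O\subseteq V$.

Choose $\bar\gamma\in M^\dagger$ with $e(\bar\gamma)=\sigma e(\gamma)$. By (2), $\bar\gamma>0$ and $v\bar\gamma=\sigma\beta$. Lemma 4 gives a compatible embedding $\iota:\widetilde K=K\langle\gamma\rangle\to M$ with $\iota\gamma=\bar\gamma$. The analogue of (8) holds in $M$ for $\bar\delta=\bar\gamma^{-1}\partial$.

### Step 1. New constants and new elements of $\Psi$

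The set $\Theta\setminus\Theta_K$ is a union of orbits of $\theta\mapsto\theta^+$, each of order type $\mathbb Z$. Choose $g_\theta\in\Omega$, for $\theta\in\Theta\setminus\Theta_K$, such that
$$g_\theta>0,\qquad vg_\theta=\theta,\qquad \delta g_\theta=g_\theta\,g_{\theta^+}.$$
On one orbit, finitely many of these conditions can be met by choosing a positive element of the lowest required value and iterating $g\mapsto\delta g/g$. Saturation then handles the whole orbit. Choose $\bar g_\theta\in M$ in the same way, using $\bar\delta$ and the values $\sigma\theta$.

The values $\theta\in\Theta\setminus\Theta_K$ are $\mathbb Q$-independent over $\Gamma_{\widetilde K}$, because their $\psi$-values are distinct and lie outside $\Psi_K$. Let $R$ be the differential ring $\widetilde K[C,(g_\theta)]$, and let $\mu$ range over the monomials in the $g_\theta$.

Every finite-dimensional $C_K$-subspace of $\widetilde K$ has a basis with distinct values. Therefore:

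> $(\ast)$ Any finitely many elements of $R$ are $C$-linear combinations of one finite family of elements $b\mu$, with $b\in\widetilde K^\times$, whose values are distinct.

Fix a $C_K$-basis $\mathcal C$ of $C$. The same observation gives
$$v\Big(\sum_{c\in\mathcal C,\ \mu}c\,\mu\,a_{c\mu}\Big)=\min_{c,\mu}v(\mu a_{c\mu})\qquad(a_{c\mu}\in\widetilde K).\tag{9}$$
These statements also hold in $M$, and they determine signs and values. So $c\mapsto\sigma c$ and $g_\theta\mapsto\bar g_\theta$ extend $\iota$ to a compatible embedding of $E_1=\operatorname{Frac}R$.

Put
$$W=CV_K\oplus\bigoplus_\theta Cg_\theta\subseteq V\cap R,$$
where $CV_K$ is the $C$-span of $V_K$. Every element of $\Theta$ is a value of $W$. Hence, for $z\in V\setminus(W+\mathcal O)$, the set
$$S(z)=v(z-W)$$
is a nonempty initial segment of $\Theta$ without a maximum. For such a segment $S$, the set $O_S=\{f\in\Omega:vf>S\}$ is a ring containing $\mathcal O$, by (7).

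### Step 2. Linear independence of the remaining cuts

This is the only step that uses (A).

**Lemma 8.** Let $a\in R$. For $1\le l\le m$, let $p_l=b_l\mu_l$ with $b_l\in\widetilde K^\times$, let $j_l\in\mathbb N$, and let $z_l\in V\setminus(W+\mathcal O)$. Suppose the pairs $(vp_l,j_l)$ are distinct. Then $a+\sum_lp_l\delta^{j_l}z_l$ lies in none of the sets $J_l=p_lO_{S(z_l)}$.

*Proof.* The $J_l$ are $\mathcal O$-submodules of $\Omega$, so they form a chain. Let $J$ be the largest, and suppose the sum lies in $J$.

We may subtract elements of $W$ from the $z_l$, adjusting $a$ so that the sum is unchanged. If $J_l\ne J$, then by (7) and (8) such a subtraction puts the $l$-th term in $J$, and we discard that term. So assume that all $J_l=J$. Then $O_{S(z_l)}=\{f:fJ\subseteq J\}$. Thus the $S(z_l)$ all equal one set $S$, and each $p_l/p_1$ is a unit of $O_S$.

Write $\Lambda w=\sum p_l\delta^{j_l}w_l$, so that $a+\Lambda z\in J$. For a net $w$, write $w\to0$ if, for each $\theta\in S$, eventually $vw>\theta$. Multiplication by an element of $O_S$ preserves this property. A constant net tends to $0$ exactly when its entries lie in $O_S$.

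*(a) There is no cancellation near the cut.* Suppose $l\ne k$ and
$$vp_l+\theta+j_l\theta^+=vp_k+\eta+j_k\eta^+\qquad(\theta,\eta\in\Theta).$$
If $\theta\ne\eta$, then by (7) the difference $vp_l-vp_k$ has the archimedean class of $\min(\theta,\eta)$. If $\theta=\eta$, then $j_l\ne j_k$, and the difference has the class of $\theta^+$. So there are only finitely many possibilities for $\min(\theta,\eta)$. Choose $\theta_0\in S$ above all those that lie in $S$.

If $w\in V^m$ and $vw\ge\theta_0$, then by (8) the terms of $\Lambda w$ outside $J$ have distinct values. So, for nets of such tuples,
$$\Lambda w/p_1\to0\iff w\to0.\tag{10}$$
After a subtraction, assume $vz\ge\theta_0$. Take a net $w$ in $W^m$ with $vw\ge\theta_0$ and $z-w\to0$. Then $(a+\Lambda w)/p_1\to0$.

*(b) The $g_\theta$ can be removed from the net.* Let $Z$ be the finite set of those $\theta$ for which $g_\theta$ occurs in $a$ or in some $\mu_l$. Put
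$$Z'=\{\theta^{+k}:\theta\in Z,\ 0\le k\le\max j_l\}.$$
For a monomial $\mu$, let $\tau(\mu)$ be the least $\theta\notin Z$ such that $g_\theta$ divides $\mu$, or $\infty$ if there is none.

The element $\delta^jg_\theta$ is a polynomial in $g_\theta,\dots,g_{\theta^{+j}}$ divisible by $g_\theta$. Hence the monomials of $p_l\delta^{j_l}g_\theta$ have $\tau=\theta$ if $\theta\notin Z$, and $\tau\in Z'\cup\{\infty\}$ if $\theta\in Z$. The monomials coming from $a$ and from the $CV_K$-parts of $w$ have $\tau=\infty$.

Delete from $w$ all $g_\theta$ with $\theta\notin Z'$. This deletes from $a+\Lambda w$ exactly the monomials with $\tau\notin Z'\cup\{\infty\}$. By (9), neither $vw$ nor $v(a+\Lambda w)$ decreases. So we still have $\Lambda(z-w)/p_1\to0$, and hence $z-w\to0$ by (10).

Now subtract a sufficiently late member of the net from $z$ and from the net. Eventually $vw>Z'\cap S$, so $w$ involves no $g_\theta$ with $\theta\in S$. The remaining $g_\theta$ lie in $O_S$ and can be dropped. We may therefore assume that the net lies in $(CV_K)^m$.

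*(c) Apply (A).* The values $v(z_1-w_1)$ are cofinal in $S$. Each of them is the value of a difference of first coordinates of two members of the net, so it lies in $\Theta\cap\Gamma_{\widetilde K}=\Theta_K$. Choose $\theta_1\in\Theta_K\cap S$ with $\theta_1\ge\theta_0$. After another subtraction, and passing to a tail of the net, assume $vz,vw\ge\theta_1$.

Write $w_l=\sum_{c\in\mathcal C}c\,w_{lc}$ with $w_{lc}\in V_K$. By (9), $vw_{lc}\ge\theta_1$. We have
$$a+\Lambda w=\sum_{c,\mu}c\,\mu\Big(a_{c\mu}+\sum_{l:\ \mu_l=\mu}b_l\delta^{j_l}w_{lc}\Big).$$
By (9), each summand divided by $p_1$ tends to $0$ along the net. Different summands involve disjoint sets of unknowns $w_{lc}$. For each summand, we choose these unknowns in $V_K$, with values at least $\theta_1$, so that the summand lies in $J$:

- If $a_{c\mu}=0$, take the unknowns to be zero. This covers all but finitely many summands.
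- If the summand has no unknowns, it is constant along the net, so it already lies in $J$.
- Otherwise take a maximizing tuple from (A). The resulting summand is either $\preceq p_l$ for some $l$, or has value at least that of the corresponding summand at every member of the net. In both cases it lies in $J$.

We obtain $w^*\in W^m$ with $vw^*\ge\theta_0$ and $a+\Lambda w^*\in J$. Then $\Lambda(z-w^*)\in J$, and (10) gives $z_1-w_1^*\in O_S$. This contradicts $v(z_1-W)=S$. ∎

### Step 3. Adjoining all logarithmic derivatives

Consider the following condition on $z\in V$:
$$\bar\gamma\,\iota z\in M^\dagger\quad\text{and}\quad e(\bar\gamma\,\iota z)=\sigma e(\gamma z).\tag{11}$$
It holds on $C$ by the choice of $\bar\gamma$. It holds on $W$ because $W$ is spanned over $C$ by elements $\delta f/f$ with $f\in E_1^\times$.

Choose a $C$-linear complement $Y$ of $W+\mathcal O$ in $V$. Since $e$ is surjective, we can define a $\sigma$-semilinear map $\iota:Y\to M$ satisfying (11). By (2),
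$$v(\iota z)=\sigma(vz)\qquad\text{for }z\in W\oplus Y\text{ with }vz<0.\tag{12}$$

Fix a finite-dimensional subspace $Y_0\subseteq Y$. The sets $\{0\}\cup\{z\in Y_0\setminus\{0\}:S(z)\supseteq S\}$ form a chain of subspaces. Take a basis $y_1,\dots,y_n$ adapted to this chain. Then
$$S\Big(\sum c_iy_i\Big)\subseteq S(y_k)\qquad\text{whenever }c_k\ne0.\tag{13}$$
Fix $N$. We apply Section 5 over $E_1$ to the tuple $u=(\delta^jy_i)_{i\le n,\,j\le N}$, assigning the set $S(y_i)$ to the entry $\delta^jy_i$. The standing assumptions of that section follow from (7) and (8).

We check that every polynomial $P=a+\sum b_{ij}U_{ij}$ of degree one is steady. Clear denominators so that its coefficients lie in $R$. Using $(\ast)$, write $b_{ij}=\sum_pc_{ijp}\,p$. Then
$$P(u)=a+\sum_{p,j}p\,\delta^jz_{pj},\qquad z_{pj}=\sum_ic_{ijp}y_i.$$
If $b_{ij}\ne0$, choose $p$ with $c_{ijp}\ne0$ and $vp=vb_{ij}$. Lemma 8, applied to the nonzero $z_{pj}$, gives $vP(u)<vb_{ij}+\theta$ for some $\theta\in S(z_{pj})$. By (13), $\theta\in S(y_i)$. So $P$ is steady.

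By Lemma 6, every nonzero polynomial $P$ over $E_1$ is steady. Given $P$, choose $w_i\in W$ so close to $y_i$ that $u^0=(\delta^jw_i)$ lies in a box for $P$. Then $P(u)\sim P(u^0)$.

The inequalities (6) at $u^0$ involve only $E_1$, so $\iota$ preserves them. By (8) and (12), the tuple $\bar u=(\bar\delta^j\iota y_i)$ lies in the corresponding box around $\iota u^0$. Hence
$$(\iota P)(\bar u)\sim\iota\big(P(u^0)\big).$$

Since $Y_0$ and $N$ were arbitrary, $E_2=E_1\langle Y\rangle$ is immediate over $E_1$, and $\delta^jy\mapsto\bar\delta^j\iota y$ defines a compatible embedding $\iota:E_2\to M$. Condition (11) holds on $W+Y+C\subseteq E_2$, and
$$V=W+Y+C+\mathfrak o.\tag{14}$$

### Step 4. The value group and the immediate part

Take log sequences $(x_n)$ over $\gamma$ in $L$ and $(\bar x_n)$ over $\bar\gamma$ in $M$. By (3), $v\bar x_n=\sigma(vx_n)$, and the values $vx_n$ are $\mathbb Q$-independent over $\Gamma_\Omega$. So $x_n\mapsto\bar x_n$ extends $\iota$ compatibly to $E_3=E_2(x_0,x_1,\dots)$.

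The H-field $\Omega(x_0,\dots,x_n)$ has largest $\psi$-value $s^{n+1}\beta$. By (F3), the real closure of $\Omega(x_0,x_1,\dots)$ is ω-free. Let $F\subseteq L$ be a newtonization of this real closure. Then
$$C_F=C,\qquad\Gamma_F=\mathbb Q\Gamma_\Omega+\sum_n\mathbb Q\,vx_n.$$

Extend $\iota$ to a maximal compatible embedding of an H-field $E$ with $E_3\subseteq E\subseteq F$. Then $E$ is real closed. We claim that $\Gamma_\Omega\subseteq\Gamma_E$.

Suppose $f\in\Omega^\times$ and $vf\notin\Gamma_E$. By (14), there is $z\in W+Y+C$ with $\gamma z-f^\dagger\in I(L)\cap F\subseteq I(F)$. By (F2), there is $t\in F^{>0}$ with $t^\dagger=\gamma z$ and $vt=vf$. By (11), there is $\bar t\in M^{>0}$ with $\bar t^\dagger=\iota(\gamma z)$ and $v\bar t=\sigma(vf)$. Since $\Gamma_E$ is divisible, $t\mapsto\bar t$ extends $\iota$ compatibly to the H-field $E(t)$. This contradicts maximality and proves the claim.

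Thus $F$ is immediate over $E$. By Lemma 2, $\iota$ extends to an embedding of $F\supseteq L_0$ into an elementary extension of $M$. This proves Theorem 7. ∎

## 7. Model completeness and decidability

Let $K\subseteq L$ be models of $T$, and let $M$ be an $|L|^+$-saturated elementary extension of $K$. Lemma 3 embeds the couple of $L$ into that of $M$ over that of $K$. Theorem 7 then embeds $L$ into $M$ over $K$. By Robinson's test, $T$ is model complete.

Now let $M\models T$ be sufficiently saturated. Embed $\mathbb R$ into $C_M$, and take a log sequence $(x_n)$ over $1$. The map $\dagger:M^{>0}\to M^\dagger$ is a surjection of $\mathbb Q$-vector spaces. Choose a section of it that sends each $x_n^\dagger$ to $x_n$, and let $x_n^r$ be the image of $rx_n^\dagger$.

By (3), the assignment $\ell_n^r\mapsto x_n^r$ embeds the H-field $\mathbb R(\ell_n^r:n\in\mathbb N,\ r\in\mathbb R)$ into $M$. The field $\mathbb T_{\log}$ is an ω-free immediate extension of this H-field. By Lemma 2 it embeds into an elementary extension of $M$. Proposition 5 and model completeness give $M\equiv\mathbb T_{\log}$.

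So $T$ is complete. It is recursively axiomatized, hence decidable. This proves Theorem 1(2).

## 8. Distality

A type $\operatorname{tp}(b/A)$ is *compressible* if for each formula $\varphi(x,y)$ there is a formula $\chi(x,z)$ with the following property. For every finite $A_0\subseteq A$, some instance $\chi(x,c)\in\operatorname{tp}(b/A)$ implies $\operatorname{tp}_\varphi(b/A_0)$. A set is compressible over $A$ if all its finite tuples have compressible type over $A$. We use two facts.

**(F6)** A theory is distal if and only if all types are compressible [CS]; see also [S, §3]. Distal theories are NIP.

**(F7)** In a countable NIP theory, every set $A$ is contained in a model compressible over $A$. If $A\subseteq B\subseteq B'$, $B$ is compressible over $A$, and $B'$ is compressible over $B$, then $B'$ is compressible over $A$ [BKS, §6, in particular Propositions 6.25 and 6.30].

In this section $\preccurlyeq$ denotes elementary inclusion.

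**Proposition 9.** Consider a complete countable theory with monster model $\mathbb M$. Suppose it has a linearly ordered home sort and further sorts $D$. Equip $D$ with a distal structure that is $\emptyset$-definable in $\mathbb M$. Assume the following for all small $M\preccurlyeq N\preccurlyeq\mathbb M$.

- **(E)** Every elementary embedding $D(N)\to D(\mathbb M)$ over $D(M)$ extends to an elementary embedding $N\to\mathbb M$ over $M$.
- **(H)** If $D(M)=D(N)$ and $b\in N$ is in the home sort, then every formula in $\operatorname{tp}(b/M)$ holds throughout some interval $[c,c']\ni b$ with $c,c'\in M$.

Then every $M$-definable relation on $D$ is definable over $D(M)$ in the given structure on $D$, and the theory is distal.

*Proof.* By (E), the type in $D$ over $D(M)$ of a tuple from $D$ determines its full type over $M$. Compactness gives the first assertion. It also shows that the instances of any one formula are covered by finitely many formulas of $D$. Consequently, formulas with object variables in $D$ are NIP, and tuples from $D$ are compressible over models.

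*The theory is NIP.* Suppose not. Then some $\varphi(x,y)$ with $x$ a single home-sort variable has the independence property. Fix a dense and codense set $X\subseteq\mathbb Q$. There are an indiscernible sequence $(a_i)_{i\in\mathbb Q}$ and an element $b$ such that $\varphi(b,a_i)$ holds exactly when $i\in X$.

Call a $\mathbb Q$-indexed family *homogeneous* if the type over $b$ of each increasing tuple depends only on which of its indices lie in $X$. Homogeneous families can be extracted by applying Ramsey's theorem to consecutive pairs of indices, one in $X$ and one outside. After an automorphism, such an extraction fixes any part of the family that was already homogeneous.

We construct enumerated countable models $M_i^n\ni a_i$ for $i\in\mathbb Q$, and $N_i^n$ for $i\in X$, increasing in $n$, such that:

- $(M_i^n)_{i\in\mathbb Q}$ is indiscernible;
- the combined family of the $M_i^n$ and $N_i^n$ is homogeneous;
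- $M_i^n\cup\{b\}\subseteq N_i^n$ and $D(N_i^n)\subseteq M_i^{n+1}$ for $i\in X$.

Every indiscernible sequence can be enlarged to an indiscernible sequence of models, so stage $0$ follows by extraction. Given stage $n$, let $d_i$ enumerate $D(N_i^n)$ for $i\in X$. We claim that there are $d_j$, for $j\notin X$, making $(M_i^nd_i)_{i\in\mathbb Q}$ indiscernible.

Consider a formula involving finitely many $M_i^nd_i$ with $i\in X$, and finitely many further $M_j^n$. Let one such $j$ vary in an interval containing none of the other indices. By homogeneity, the truth value depends only on whether $j\in X$. It cannot alternate, because $(M_i^n)_i$ is indiscernible and the formula is NIP with the $d_i$ as object variables. So the indices outside $X$ can be moved into $X$, one at a time, without changing the type. The claim follows by compactness.

Enlarge $(M_i^nd_i)_i$ to an indiscernible sequence of models $M_i^{n+1}$. Choose the $N_i^{n+1}$ and extract again. This completes the construction.

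Let $M_i$ and $N_i$ be the unions over $n$. For $i\in X$ we have $D(M_i)=D(N_i)$. By (H) and homogeneity, there are fixed coordinates $c_i,c_i'$ of $M_i$ such that
$$b\in[c_i,c_i']\subseteq\varphi(\mathbb M,a_i)\qquad(i\in X).$$
The inclusion holds for all $i\in\mathbb Q$ by indiscernibility. The sequences $(c_i)$ and $(c_i')$ are monotone, so $b\in[c_i,c_i']$ for all $i$ as well. Then $\varphi(b,a_i)$ holds for all $i$, a contradiction.

*The theory is distal.* Fix a set $A$ and a single element $b$. By (F7), choose a model $M_0\supseteq A$ compressible over $A$. Given $M_n$, choose a model $N_n$ containing $M_n$, $b$ and all earlier $N_k$. Then choose a model $M_{n+1}$ containing $M_n\cup D(N_n)$ and compressible over it.

The set $M_n\cup D(N_n)$ is compressible over $M_n$. By transitivity, $M=\bigcup M_n$ is compressible over $A$. With $N=\bigcup N_n$ we have $M\preccurlyeq N$, $b\in N$ and $D(M)=D(N)$.

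So either $b\in M$, or (H) shows that the formula $z_1\le x\le z_2$ witnesses compressibility of $\operatorname{tp}(b/M)$. By transitivity, $\operatorname{tp}(b/A)$ is compressible. Transitivity extends this to finite tuples, and (F6) gives distality. ∎

*Proof of Theorem 1(1) and (3).* We apply Proposition 9 twice.

**The couple.** Take the complete theory of a logarithmic couple, with home sort $\Gamma$. Let $D$ be the disjoint union of $(\Psi^0,<)$ and the real closed field $C$. Both are distal, and so is their disjoint union. Lemma 3 gives (E).

For (H), let $b\notin\Gamma$ lie in an elementary extension with the same $D$. Then $b$ has no best approximation in $\Gamma$. In particular, it lies between two elements of $\Gamma$. If $\bar b$ realizes the same cut, the cut remark gives an isomorphism $\Gamma+Cb\cong\Gamma+C\bar b$ of logarithmic couples over $\Gamma$. By model completeness, $b$ and $\bar b$ have the same type over $\Gamma$ and $C$. Compactness gives (H).

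Thus logarithmic couples are distal, and their definable subsets of $C^n$ are semialgebraic.

**The field.** Take the theory $T$, and add its interpretable couple as the sorts $D$. We have just shown that $D$ is distal. Theorem 7 and model completeness give (E).

For (H), let $K\preccurlyeq N$ be models with the same couple, and let $b\in N\setminus K$. The extension is immediate, so $b$ has no best approximation in $K$ and lies between two elements of $K$. Let $\bar b\in\mathbb M$ realize the same cut. By (F5), $K\langle b\rangle\cong K\langle\bar b\rangle$ over $K$. By (F3) and (F4), this isomorphism extends to an embedding $K_1\to\mathbb M$, where $K_1\subseteq N$ is a newtonization of $K\langle b\rangle$.

We check that $K_1\models T$. It is henselian and immediate over $K$, hence real closed. Also $K_1^\dagger=K^\dagger+I(K_1)$, so $K_1$ is a logarithmic field. A gap element over $N$ is also a gap element over $K_1$. Since $N^\dagger=K_1^\dagger+I(N)$, the spaces $V_N$ and $V_{K_1}$ agree modulo infinitesimals. Hence (A) passes from $N$ to $K_1$.

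By model completeness, the inclusion $K_1\subseteq N$ and the embedding $K_1\to\mathbb M$ are both elementary. Thus $\operatorname{tp}(b/K)=\operatorname{tp}(\bar b/K)$, and compactness gives (H).

By Proposition 9, $T=\operatorname{Th}(\mathbb T_{\log})$ is distal, and it induces on $(\Gamma,C)$ exactly the structure of the two-sorted couple. ∎
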